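\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem*{hyp}{Hypothesis $\mathrm{H}(\kappa)$}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Poi}{\mathrm{Poisson}}
\newcommand{\Bin}{\mathrm{Bin}}

\title{Phase transition for detecting a small community:\\ one edge density determines all the others}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a community contains fewer than $\sqrt n$ of the $n$ nodes of a network, efficient detection is conjectured to stop at the log-density threshold. There is a separate conjecture for each edge density, for models with and without degree matching, and for hypergraphs of each order. We prove that they all follow from the conjecture for graphs at one density. Suppose that, for each community size, exact recovery is hard just below the threshold at edge density $n^{-\delta}$ for a single irrational $\delta\in(0,1)$. Then detection is hard below the threshold at every density, in the degree-matched block model, and in uniform hypergraphs of every order. In particular, the conjectured optimality of the economic scan test in the degree-matched model is equivalent to the planted dense subgraph conjecture, and so is the corresponding conjecture for hypergraphs. It follows that the best known approximation exponents for Densest $k$-Subgraph and Minimum $k$-Union are optimal under a hypothesis on graphs of one density, such as $n^{-\sqrt2/1000}$. The proof is a reduction that uses one network to simulate many small, independent networks with prescribed parameters.
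\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose we observe an undirected network on $n$ nodes and want to know whether about $N\ll n$ of them form a community. Two members are joined with probability $a$, and two non-members with a smaller probability $c$. The statistical limits of this problem are well studied \cite{ACV}. We ask when it can be solved in polynomial time.

Jin, Ke, Turner and Zhang \cite{JKTZ} observed that tests based on degrees owe their power to the choice of model. They studied a block model in which every node has the same expected degree, and showed that the SgnQ test attains a low-degree computational lower bound (CLB) when $N\gg\sqrt n$. For $N\ll\sqrt n$, their lower bound applies only when the node-wise signal-to-noise ratio $(a-c)/\sqrt c$ tends to zero. For larger ratios they conjectured the CLB from the economic scan test (EST), which searches for a dense subgraph of bounded size. They asked whether some other framework for computational hardness gives a matching lower bound.

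To describe the conjecture, let $u_1,\dots,u_n$ be iid Bernoulli$(N/n)$ labels and let $\cC=\{i:u_i=1\}$ be the community. Given the labels, edges are independent. We consider two models.
\begin{itemize}
\item In the \emph{plain model} $\sP_r(n,N,a,c)$, with $r\ge2$, a set of $r$ nodes is a hyperedge with probability $a$ if it lies in $\cC$, and with probability $c$ otherwise. Under the null hypothesis, every $r$-set is a hyperedge with probability $c$.
\item In the \emph{degree-matched model} $\sM(n,N,a,c)$ of \cite{JKTZ}, two nodes are joined with probability $a$, $b$ or $c$ according as two, one or none of them are members. The null is the Erd\H{o}s--R\'enyi graph $G(n,\alpha)$. Here
\begin{equation}\label{eq:b}
b=c-\frac{(a-c)N}{n-2N},\qquad \alpha=\frac Nn\,a+\Bigl(1-\frac Nn\Bigr)b=\frac Nn\,b+\Bigl(1-\frac Nn\Bigr)c .
\end{equation}
\end{itemize}
Write $N=n^{\kappa}$, $a=n^{-\omega}$ and $c=n^{-\delta}$, with $\kappa<1/2$. EST succeeds when $\omega<\kappa\delta$ \cite[Theorem 2.7]{JKTZ}. The boundary
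\begin{equation}\label{eq:threshold}
\omega=\kappa\delta,\qquad\text{that is,}\qquad a=c^{\kappa},
\end{equation}
is the \emph{log-density threshold} of Bhaskara et al.\ \cite{BCCFV}. The conjecture is that no polynomial-time test works below it, that is, when $\omega>\kappa\delta$. For $\sP_2$ this is known as the planted dense subgraph conjecture. Versions of it for graphs \cite{CDK} and for hypergraphs \cite{CDM} are used as separate assumptions in the theory of approximation algorithms.

The evidence for these conjectures concerns restricted algorithms: Sherali--Adams relaxations \cite{CM}, sum-of-squares relaxations \cite{JPRX}, and low-degree polynomials \cite{DMW}. Such evidence does not extend to all algorithms automatically, and the general low-degree conjecture is now known to be false \cite{Mao}. Reductions do apply to all algorithms. However, the reductions from planted clique in \cite{HWX,BBH,BB20,BJ} produce networks in which $a$ and $c$ have the same order, and \cite{DMW} note the lack of reductions when $a/c$ is a power of $n$. The conjecture might therefore have been true at one density and false at another, or true for graphs and false for hypergraphs.

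\subsection{Results and contributions}

We give a reduction that changes the edge density, the order of the hyperedges and the treatment of degrees, while losing arbitrarily little in the threshold \eqref{eq:threshold}. Its starting point is a weak special case of the conjecture: exact recovery in graphs is hard just below the threshold, at one irrational value of $\delta$. We call this hypothesis $\rH(\kappa)$. It has the following consequences.

First, EST attains the CLB of the degree-matched model for $N\ll\sqrt n$, at every density (Theorem~\ref{thm:matched}). This gives a tight lower bound, by reduction, in the range left open by \cite{JKTZ}.

Second, the threshold for detecting a dense subhypergraph, found in \cite{DMW} for low-degree polynomials, holds for all polynomial-time tests, for every order $r$ and every community size (Theorem~\ref{thm:hyper}). Thus the conjecture for graphs implies the conjecture for hypergraphs.

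Third, the approximation exponents $1/4$ for Densest $k$-Subgraph \cite{BCCFV} and for Minimum $k$-Union \cite{CDM} are optimal (Corollary~\ref{cor:approx}). For the second problem, \cite{CDM} assumed the hypergraph conjecture.

The converse implications also hold, so the conjectures for graphs, for degree-matched graphs and for hypergraphs are equivalent (Theorem~\ref{thm:equiv}). The reduction is unconditional. The lower bounds are conditional, and we do not derive $\rH(\kappa)$ from the planted clique conjecture.

Compared with Hirahara and Shimizu \cite{HS}, who proved that many forms of the planted clique conjecture are equivalent, our reduction changes the edge probabilities by polynomial factors and passes from graphs to hypergraphs. Luo and Zhang \cite{LZ} asked whether planted clique is equivalent to its hypergraph version. We settle the analogous question in the log-density regime, but not their question itself. In \cite{CDK,CDM} the dense subgraph is chosen by an adversary. Here it is random, in both the hypothesis and the conclusions, which makes both of them stronger.

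Several ingredients come from earlier work. Growing a set by taking neighborhoods and intersecting with the neighborhoods of guessed members is the caterpillar method of \cite{BCCFV}. There it solves instances above the threshold; we use it to generate new instances below the threshold. Testing a node through its neighborhood goes back to \cite{AAK}, and Poisson thinning is used in \cite{HWX,BBH}. The special role of irrational exponents is familiar from the zero--one law of Shelah and Spencer \cite{SS}.

\medskip\noindent{\bf Notations:} $\Bin(n,p)$ is the binomial law, and TV is total variation distance. For $x\in[0,1)$, we write $\bar x=-\log(1-x)$, so that a $\Poi(\bar x)$ variable is positive with probability $x$. The \emph{error sum} of a test is the sum of its type I and type II errors. Algorithms may be randomized and know the parameters, which we assume computable in polynomial time. We treat the sampling of Bernoulli and Poisson variables as exact, since the rounding errors can be made exponentially small.

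\section{Main results}

Section~\ref{subsec:hyp} states the hypothesis and Section~\ref{subsec:reduction} states the reduction. Sections~\ref{subsec:matched} and~\ref{subsec:hyper} apply it to the degree-matched model and to hypergraphs. Section~\ref{subsec:phase} gives the equivalence and the resulting phase transition. All proofs are in the appendix.

\subsection{The hardness hypothesis}\label{subsec:hyp}

Fix $\kappa\in(0,1/2]$.

\begin{hyp}
There is an irrational $\delta\in(0,1)$ with the following property. For values $\omega>\kappa\delta$ arbitrarily close to $\kappa\delta$, at least one of the models $\sP_2(n,n^\kappa,n^{-\omega},n^{-\delta})$ and $\sM(n,n^\kappa,n^{-\omega},n^{-\delta})$ admits no polynomial-time algorithm that outputs $\cC$ exactly with probability tending to $1$.
\end{hyp}

The hypothesis rules out only exact recovery with high probability. Our conclusions rule out much less successful algorithms. We call a testing problem \emph{hard} if there is $\gamma>0$ such that no polynomial-time test has error sum at most $1-n^{-\gamma}$ for all large $n$. We say that \emph{$\rH$ holds near $1/2$} if $\rH(\kappa)$ holds for $\kappa=1/2$, or for values of $\kappa$ arbitrarily close to $1/2$.

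\subsection{A reduction that preserves the threshold}\label{subsec:reduction}

It is convenient to reduce to one general problem. A \emph{layered problem} has a fixed number $s_0$ of layers on the same $n$ nodes, and layer $s$ has an order $r_s\ge1$. Under the alternative, the labels $u_i$ are iid Bernoulli$(N/n)$. Given the labels, we observe independent counts
\begin{equation}\label{eq:layered}
Y_s(e)\sim\Poi\Bigl(\lambda_s+\mu_s\prod_{i\in e}u_i\Bigr),\qquad e\subset[n],\quad |e|=r_s,\quad 1\le s\le s_0 .
\end{equation}
Under the null, all $u_i$ are zero. The problem is \emph{$\kappa$-admissible} if there are constants $0<\kappa_0<\kappa$ and real constants $\omega_s>\kappa\delta_s$ such that, for large $n$,
\begin{equation}\label{eq:admissible}
1\le N\le n^{\kappa_0},\qquad n^{-\delta_s}\le\lambda_s\le n^{O(1)},\qquad 0\le\mu_s\le n^{-\omega_s}.
\end{equation}
The constants $\delta_s$ and $\omega_s$ may be negative. Admissibility is an open condition on $\kappa$.

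\begin{thm}[The reduction]\label{thm:reduction}
Fix $\kappa\in(0,1/2]$, an irrational $\delta\in(0,1)$ and a $\kappa$-admissible layered problem. There are $\epsilon,\gamma>0$ with the following property. Suppose a polynomial-time test for the layered problem has error sum at most $1-n^{-\gamma}$ for all large $n$. Then for every $\omega\in[\kappa\delta,\kappa\delta+\epsilon]$, a polynomial-time algorithm recovers the community exactly, with probability tending to $1$, in both $\sP_2(m,m^\kappa,m^{-\omega},m^{-\delta})$ and $\sM(m,m^\kappa,m^{-\omega},m^{-\delta})$.

In particular, $\rH(\kappa)$ implies that every $\kappa$-admissible layered problem is hard.
\end{thm}

Here is the idea. At the threshold, the number of nodes and the number of members form a pair $(X,X^\kappa)$, and so do the two edge probabilities. Products of such pairs have the same form. Hence, if we repeatedly take neighborhoods and intersect with the neighborhoods of a few guessed members, we obtain sets with about $m^y$ nodes and $m^{\kappa y}$ members, where $y\in\mathbb Z+\delta\mathbb Z$. When $\delta$ is irrational, these exponents are dense in $(0,1)$.

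We use one such set as the nodes of a new network, and we grow a further set around each of these nodes. Another such set supplies the hyperedges: each of its nodes that is adjacent to exactly $r$ of the grown sets creates a hyperedge on the corresponding $r$ nodes. The new network has $n=m^x$ nodes for a very small $x$. This makes the dependence between hyperedges negligible, and likewise the effect of hyperedges that lie only partly in the community. The output is then close in total variation to \eqref{eq:layered}.

\subsection{The computational lower bound and the optimality of EST}\label{subsec:matched}

In the next two theorems, $\kappa_0,\delta_0,\omega_0$ are positive constants and the parameters satisfy
\begin{equation}\label{eq:target}
1\le N\le n^{\kappa_0},\qquad n^{-\delta_0}\le c\le a\le0.9,\qquad a-c\le n^{-\omega_0}.
\end{equation}
Dense networks, with $c$ constant, are covered by taking $\delta_0$ small.

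\begin{thm}[Lower bound under degree matching]\label{thm:matched}
Suppose \eqref{eq:target} holds with $\delta_0<1$, and $\rH(\kappa)$ holds for some $\kappa$ with $\kappa_0<\kappa<\omega_0/\delta_0$. Then testing in $\sM(n,N,a,c)$ is hard.
\end{thm}

The interval for $\kappa$ is nonempty exactly when $\omega_0>\kappa_0\delta_0$. This is the complement, up to the boundary, of the condition under which EST succeeds. Degree matching requires $b<c$, while the layers in \eqref{eq:layered} can only add edges. The proof uses a layer of order one to make coins whose bias depends on the unknown label, and deletes edges with these coins.

\subsection{Hypergraphs and approximation}\label{subsec:hyper}

\begin{thm}[Lower bound for hypergraphs of every order]\label{thm:hyper}
Fix $r\ge2$ and suppose \eqref{eq:target} holds. Testing in $\sP_r(n,N,a,c)$ is hard in each of the following cases.
\begin{enumerate}[label=(\roman*)]
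\item $\rH(\kappa)$ holds for some $\kappa$ with $\kappa_0<\kappa<\omega_0/\delta_0$.
\item $\rH$ holds near $1/2$, $\kappa_0\in[1/2,1)$, and $\omega_0>\delta_0/2+r(\kappa_0-1/2)$.
\end{enumerate}
\end{thm}

Both bounds are tight. Let $N=n^{\kappa_0}$, $a=n^{-\omega_0}$ and $c=n^{-\delta_0}$, with $0<\omega_0<\delta_0<r-1$. By \cite[Theorem 2.1]{DMW}, a polynomial of constant degree gives a test with vanishing errors if $\kappa_0<1/2$ and $\omega_0<\kappa_0\delta_0$, or if $\kappa_0\ge1/2$ and $\omega_0<\delta_0/2+r(\kappa_0-1/2)$.

In Densest $k$-Subgraph we seek $k$ nodes of a graph that span as many edges as possible. In Minimum $k$-Union we are given $M$ sets and seek $k$ of them with the smallest union. For every $\eta>0$, these problems have polynomial-time approximations within $O(n^{1/4+\eta})$ \cite{BCCFV} and $O(M^{1/4+\eta})$ \cite{CDM}, respectively.

\begin{cor}[Optimal approximation exponents]\label{cor:approx}
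Suppose $\rH$ holds near $1/2$. For every $\eta>0$, no polynomial-time algorithm approximates Densest $k$-Subgraph within $n^{1/4-\eta}$, or Minimum $k$-Union within $M^{1/4-\eta}$.
\end{cor}

The exponent $\delta$ in the hypothesis may be arbitrarily small. The community is then denser than its background by only about $n^{\delta/2}$, and the reduction amplifies this gap to the optimal $n^{1/4-\eta}$.

\subsection{The phase transition}\label{subsec:phase}

In the next theorem $N=n^{\kappa}$, $a=n^{-\omega}$ and $c=n^{-\delta}$ with $0<\omega<\delta$. A test is \emph{consistent} if its error sum tends to $0$.

\begin{thm}[Equivalence of the conjectures]\label{thm:equiv}
The following statements are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\rH(\kappa)$ holds for every $\kappa\in(0,1/2)$.
\item $\sM$ has no consistent polynomial-time test whenever $0<\kappa<1/2$, $\delta<1$ and $\omega>\kappa\delta$.
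\item $\sP_2$ has no consistent polynomial-time test whenever $0<\kappa<1/2$, $\delta<1$ and $\omega>\kappa\delta$.
\item For every $r\ge2$, $\sP_r$ has no consistent polynomial-time test whenever $0<\kappa<1$, $\delta<r-1$ and $\omega>\max\{\kappa\delta,\ \delta/2+r(\kappa-1/2)\}$.
\end{enumerate}
If they hold, then all the testing problems in (b)--(d) are hard.
\end{thm}

Under any of these statements, the degree-matched model with $\kappa<1/2$ and $\omega<\delta<1$ has the following phases.
\begin{center}
\begin{tabular}{lll}
\toprule
Region & Unlimited time & Polynomial time\\
\midrule
$\omega<\kappa\delta$ & possible & possible, by EST\\
$\kappa\delta<\omega<\kappa$ & possible (Lemma~\ref{lem:certify}) & hard\\
\bottomrule
\end{tabular}
\end{center}
In the coordinates of \cite{JKTZ}, the CLB is at node-wise signal-to-noise ratio $c^{\kappa-1/2}$, up to a factor $n^{o(1)}$. It depends on the background density, as they anticipated.

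\section{Discussions}

Theorem~\ref{thm:reduction} can also be read as a statement about algorithms. A test that beats the log-density threshold by a polynomial factor for one hypergraph order and one density would beat it for graphs at every irrational density, over an interval of community sizes. The reduction calls the test polynomially many times, so all our results remain true with polynomial time replaced by time $\exp(n^{o(1)})$.

Four questions remain open. We do not know whether the planted clique conjecture implies $\rH(\kappa)$. The density in the hypothesis must be irrational, since a rational $\delta$ generates only finitely many exponents in $(0,1)$; the conclusions have no such restriction. The reduction preserves $\kappa$, so we do not know whether a hypothesis at one community size gives the tight threshold at all sizes. Finally, we do not treat the degree-matched model with $N\gg\sqrt n$. For dense networks, reductions in that range are given in \cite{BB20,BJ}.

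\appendix

\section{Proof of Theorem~\ref{thm:reduction} (The reduction)}

\subsection{Setup and preliminary facts}

The input is a graph on $m$ nodes. Denote its labels by $\sigma_v$, its community by $S$, and put $k=m^\kappa$. A pair containing two, one or no members is joined with probability $p=m^{-\omega}$, $q'$ or $q=m^{-\delta}$, respectively. In both models,
\begin{equation}\label{eq:source}
m^{-\kappa\delta-\epsilon}\le p\le m^{-\kappa\delta},\qquad (1-2m^{-(1-\delta)/2})\,q\le q'\le q .
\end{equation}
Indeed, $q'=q$ in the plain model. In the degree-matched model, \eqref{eq:b} gives $1-q'/q\le2kp/(mq)\le2m^{-(1-\kappa)(1-\delta)}$, and $\kappa\le1/2$.

The constant $\epsilon$ is chosen last and is sufficiently small. The letter $C$ denotes constants that depend on neither $m$ nor $\epsilon$. We take $m$ large throughout. We reveal labels and edges as they are needed, and call them \emph{fresh} until then. An edge is revealed only together with the labels of its endpoints. Thus fresh labels are iid, and fresh edges are independent given the labels.

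We use three standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item The TV distance between $\Poi(\lambda)$ and $\Poi(\lambda')$ is at most $|\lambda-\lambda'|$.
\item The TV distance between $\Bin(\ell,\pi)$ and $\Poi(\ell\pi)$ is at most $\pi$ \cite{BH}.
\item Let $X_w$ be independent random vectors, each equal to $0$ or to a standard basis vector, and let $\pi_w=\mathbb P(X_w\ne0)$. Then $\sum_wX_w$ is within TV distance $\sum_w\pi_w^2$ of a vector of independent Poisson variables with the same means. This is Le Cam's coupling \cite{LeCam} of a Bernoulli$(\pi_w)$ variable with a $\Poi(\pi_w)$ variable, applied to each $w$.
\end{enumerate}

Our algorithm produces a list of candidates for $S$, and the next lemma lets it recognize the right one. Call a set $T$ \emph{certified} if $|T|\le2k$ and every node of $T$ has at least $kp/4$ neighbors in $T$.

\begin{lemma}\label{lem:certify}
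Suppose $0<\omega<\min\{\kappa,\delta\}$ and $0\le q'\le q$. With probability $1-o(1)$, the set $S$ is nonempty and certified, and every certified set is contained in $S$. In an Erd\H{o}s--R\'enyi graph with edge probability at most $q$, with probability $1-o(1)$ no nonempty set is certified.
\end{lemma}

\begin{proof}
Since $kp$ is a positive power of $m$, Chernoff bounds show that $|S|=(1+o(1))k$ and that $S$ is certified, with probability $1-o(1)$. Condition on a set $S$ with $|S|\le2k$. Suppose $T$ is certified and $T'=T\setminus S$ has size $\ell\in[1,2k]$. Then at least $\ell kp/8$ edges join $T'$ to $T'\cup S$. For a fixed $T'$, the number of such edges is dominated by a binomial variable with mean at most $4k\ell q$. The event therefore has probability at most $(32eq/p)^{\ell kp/8}\le e^{-\ell kp/8}$. Summing over at most $m^\ell$ sets $T'$ and over $\ell\ge1$ gives $o(1)$. The same bound with $S=\emptyset$ proves the last claim.
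\end{proof}

\subsection{Growing sets with prescribed exponents}

A \emph{schedule} is a sequence $f_1,\dots,f_J$ of nonnegative integers. Its \emph{levels} are
\[
y_0=0,\qquad y_j=y_{j-1}+1-(f_j+1)\delta .
\]
It has \emph{margin} $\rho$ if $0<\rho\le\min\{\delta,1-\delta\}$, $y_j\ge\rho$ for $1\le j\le J$, and $y_j\le\delta-\rho$ for $j<J$. In that case $(f_j+1)\delta<1+\delta$, so every $f_j$ is at most $F=\lfloor1/\delta\rfloor$.

\begin{lemma}\label{lem:schedule}
For every nonempty open interval $I\subset(0,1)$, there is a schedule with positive margin and $y_J\in I$.
\end{lemma}

\begin{proof}
For $j\ge0$, let $\tilde y_j\in[0,\delta)$ be the residue of $j$ modulo $\delta$. Since $\delta$ is irrational, the numbers $\tilde y_j$ with $j\ge1$ are nonzero and dense in $(0,\delta)$. The number $\tilde y_{j-1}+1-\tilde y_j$ is a positive multiple of $\delta$, so it equals $(f_j+1)\delta$ for an integer $f_j\ge0$. The intervals $(1-(f+1)\delta,\,1-f\delta)$, $f\ge0$, cover all but finitely many points of $(0,1)$. Choose $f$ so that this interval meets $I$. By density there is $J$ with $\tilde y_{J-1}+1-(f+1)\delta\in I$. The schedule $f_1,\dots,f_{J-1},f$ has the required properties.
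\end{proof}

A \emph{block} is a set of $m_0=\lfloor m^{1-2\epsilon}\rfloor$ nodes. Fix a schedule with margin $\rho$, distinct nodes $h_1,\dots,h_F$ called \emph{seeds}, a set $R$ of \emph{roots}, and $J$ blocks, all disjoint. Put $B_{i,0}=\{i\}$ for $i\in R$. For $j=1,\dots,J$, let $B_{i,j}$ consist of the nodes in the $j$th block that
\begin{itemize}
\item are adjacent to all of $h_1,\dots,h_{f_j}$,
\item have a neighbor in $B_{i,j-1}$, and
\item have no neighbor in $B_{i',j-1}$ for any other root $i'$.
\end{itemize}
We say that $B_{i,J}$ is \emph{grown} from $i$. For each $j$, the sets $B_{i,j}$ are disjoint. Their nominal sizes and nominal numbers of members are given by $\beta_0=\beta_0^*=1$ and
\[
\beta_j=m_0\,q^{f_j+1}\beta_{j-1},\qquad \beta_j^*=m_0\,(k/m)\,p^{f_j+1}\beta_{j-1}^* .
\]
By \eqref{eq:source},
\begin{equation}\label{eq:beta}
m^{y_j-C\epsilon}\le\beta_j\le m^{y_j},\qquad m^{\kappa y_j-C\epsilon}\le\beta_j^*\le m^{\kappa y_j}.
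\end{equation}
Put $\xi=m^{-\kappa\rho/3}$. We call step $j$ \emph{regular} if, uniformly over $i\in R$,
\begin{equation}\label{eq:regular}
|B_{i,j}|=(1+O(\xi))\,\beta_j,\qquad |B_{i,j}\cap S|=(\sigma_i+O(\xi))\,\beta_j^* .
\end{equation}
Step $0$ is regular. The implied constants may grow with $j$, which is bounded.

\begin{lemma}\label{lem:hit}
Suppose $|R|\le1/\xi$, $y_j\le\delta-\rho$, and step $j$ is regular. Put $g_j=q\beta_j$ and $g_j^*=p\beta_j^*$. Then $g_j\le\xi g_j^*$ and $g_j^*\le\xi^3$. Let $w$ be a node outside the sets $B_{i,j}$ whose edges to them are fresh, and let $e\subset R$ have a fixed size $r\ge1$. Given $\sigma_w$, the probability that $w$ has a neighbor in $B_{i,j}$ for exactly the roots $i\in e$ is
\[
(1+O(\xi))\,g_j^{\,r}\quad\text{if }w\notin S,\qquad\qquad\Bigl(\prod_{i\in e}\sigma_i+O(\xi)\Bigr)(g_j^*)^r\quad\text{if }w\in S .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:source} and \eqref{eq:beta}, $g_j^*\le m^{\kappa(y_j-\delta)}\le\xi^3$. Also
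\[
g_j/g_j^*\le m^{(1-\kappa)(y_j-\delta)+C\epsilon}\le m^{-\rho/2+C\epsilon}\le\xi,
\]
and $q'=(1+O(\xi))q$ because $\rho\le1-\delta$. If $w\notin S$, its expected number of neighbors in $B_{i,j}$ is $(1+O(\xi))g_j$. If $w\in S$, it is
\[
p\,|B_{i,j}\cap S|+O(g_j)=(\sigma_i+O(\xi))\,g_j^* .
\]
These expectations are $O(\xi^3)$, so the probability of at least one neighbor satisfies the same estimates. The events for different roots are independent, since the sets are disjoint. The probability of having no neighbor in the sets with $i\notin e$ is $1-O(|R|\xi^3)=1-O(\xi)$. Multiplying gives the claim.
\end{proof}

\begin{lemma}\label{lem:growth}
Suppose the seeds are members, $|R|\le1/\xi$, and all labels and edges involving the blocks are fresh. With probability at least $1-\exp(-m^{\kappa\rho/4})$, all the steps $1,\dots,J$ are regular.
\end{lemma}

\begin{proof}
Suppose step $j-1$ is regular. The nodes of the $j$th block make their choices independently. By Lemma~\ref{lem:hit} with $r=1$, each of them is a non-member and joins $B_{i,j}$ with probability
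\[
(1-k/m)\,(q')^{f_j}\,(1+O(\xi))\,g_{j-1}=(1+O(\xi))\,\beta_j/m_0 .
\]
Each is a member and joins $B_{i,j}$ with probability
\[
(k/m)\,p^{f_j}\,(\sigma_i+O(\xi))\,g_{j-1}^*=(\sigma_i+O(\xi))\,\beta_j^*/m_0 .
\]
So $|B_{i,j}\setminus S|$ and $|B_{i,j}\cap S|$ are binomial, with means $(1+O(\xi))\beta_j$ and $(\sigma_i+O(\xi))\beta_j^*$. Since $y_j\ge\rho$, \eqref{eq:beta} gives $\beta_j^*\le\xi\beta_j$ and $\xi^2\beta_j^*\ge m^{\kappa\rho/3-C\epsilon}$. By Bernstein's inequality, the two counts are within $\xi\beta_j$ and $\xi\beta_j^*$ of their means, except with probability $\exp(-\Omega(m^{\kappa\rho/3-C\epsilon}))$. This gives \eqref{eq:regular}. A union bound over $i$ and $j$ finishes the proof.
\end{proof}

\subsection{The algorithm}

\paragraph{Constants.} We choose them in the following order.
\begin{enumerate}
\item By Lemma~\ref{lem:schedule}, choose a schedule, called the \emph{short schedule}, with final level $\delta-t$ for some $0<t<1/(2\max_sr_s)$. Let $\rho\le t$ be a margin for it. From now on $\xi=m^{-\kappa\rho/3}$, $g=g_J$ and $g^*=g_J^*$ refer to this schedule. By \eqref{eq:beta},
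\begin{equation}\label{eq:g}
g\le m^{-t},\qquad g^*\ge m^{-\kappa t-C\epsilon}.
\end{equation}
\item Put
\[
\Gamma=1+\max_s\bigl(r_s+|\delta_s|+|\omega_s|/\kappa\bigr),\qquad x=\frac{\kappa\rho}{10\,\Gamma},\qquad n=\lceil m^x\rceil .
\]
The simulated problem will have $n$ nodes. Since $n^\Gamma=O(\xi^{-0.3})$, we have
\begin{equation}\label{eq:small}
n\le1/\xi,\qquad \xi n^\Gamma=O(1/n).
\end{equation}
\item By Lemma~\ref{lem:schedule}, choose $s_0+1$ further schedules, with final levels $\delta+z_0$ and $r_st+z_s$ for $1\le s\le s_0$, where
\begin{equation}\label{eq:z}
x\kappa_0/\kappa<z_0<x,\qquad -x\omega_s/\kappa<z_s<-x\delta_s .
\end{equation}
These intervals are nonempty by admissibility. The final levels lie in $(0,1)$, because $|z_s|\le x\Gamma\le\rho/20$ for $0\le s\le s_0$. The margins of these schedules may be much smaller than $\rho$.
\item Put $\eta=1-z_0/x\in(0,1)$. Choose $\epsilon$ small enough for all these schedules, and put $L=\lceil m^\epsilon\rceil$ and $\gamma=\min\{\eta/2,\ \epsilon/(4x)\}$.
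\end{enumerate}

Let $\phi$ be the given test, with $\phi=1$ meaning rejection of the null. Let $V_0$ be the first $\lfloor m/2\rfloor$ nodes. Cut the other nodes into blocks. Reserve one block for the seeds, separate blocks for each of the $s_0+1$ further schedules, and separate blocks for the short schedule in each of $L$ repetitions. This uses $O(m^\epsilon)$ blocks, and about $m^{2\epsilon}/2$ are available.

Below, to \emph{guess} a quantity means to try all its possible values. A guess is discarded if it leads to an invalid probability or Poisson mean.

\paragraph{Step 1: pools.} Guess distinct nodes $h_0,h_1,\dots,h_F$ in the seed block. From the single root $h_0$, grow a set $A$ with the schedule of final level $\delta+z_0$, and sets $W_s$ with the schedules of final levels $r_st+z_s$. We call these sets \emph{pools}. Split each pool into $L$ parts $A^\tau$ or $W_s^\tau$, $\tau\in[L]$, by assigning its nodes independently and uniformly. Guess the number of members in each pool, and set
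\[
K_0=\frac{|A\cap S|}{L},\qquad K_s=\frac{|W_s\cap S|}{L},\qquad U_s=\frac{|W_s\setminus S|}{L},
\]
\[
\pi_0=\frac{N}{K_0\,p},\qquad \pi_s=\frac{\mu_s}{K_s(g^*)^{r_s}},\qquad \nu_s=\pi_sU_s\,g^{r_s}.
\]

\paragraph{Step 2: simulation.} For each $v\in V_0$ and each $\tau\in[L]$, build an instance $Y^{v,\tau}$ as follows.
\begin{enumerate}[label=(\alph*)]
\item Let $R$ contain each neighbor of $v$ in $A^\tau$ independently with probability $\pi_0$. If $|R|>n$, output the zero instance. Otherwise add $n-|R|$ dummy nodes, and name the resulting nodes $1,\dots,n$ by a uniformly random bijection.
\item Grow sets $B_i$, $i\in R$, with the short schedule and the blocks of repetition $\tau$.
\item Start with all counts equal to zero. For each layer $s$ and each $w\in W_s^\tau$, let $e(w)$ be the set of $i\in R$ such that $w$ has a neighbor in $B_i$. If $|e(w)|=r_s$, add $1$ to $Y_s(e(w))$ with probability $\pi_s$.
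\item Add to each $Y_s(e)$ an independent Poisson variable. Its mean is $\lambda_s-\nu_s$ if $e\subset R$, and $\lambda_s$ otherwise.
\end{enumerate}

\paragraph{Step 3: a candidate.} Sample $L$ independent instances from the null of the layered problem, and let $\hat P$ be the fraction of them on which $\phi=1$. Put
\[
T_0=\Bigl\{v\in V_0:\ \frac1L\sum_{\tau=1}^L\phi(Y^{v,\tau})\ge\hat P+\frac{n^{-\gamma}}2\Bigr\}.
\]
The candidate is the set of all nodes with at least $kp/4$ neighbors in $T_0$.

\medskip
The algorithm outputs the union, over all guesses, of the candidates that are certified. There are $O(m^{F+s_0+2})$ guesses, so it runs in polynomial time.

\subsection{Analysis for the correct guess}

With probability $1-o(1)$, the seed block contains at least $F+1$ members. The \emph{correct guess} takes $h_0,\dots,h_F$ to be the first $F+1$ of them, and uses the true numbers of members in the pools. Let $\mathcal F$ record the labels of all nodes outside the blocks of the $L$ repetitions, the edges examined in Step 1, and the splitting of the pools.

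\begin{lemma}\label{lem:pools}
For the correct guess, the following statements hold with probability $1-o(1)$. They depend only on $\mathcal F$.
\begin{enumerate}[label=(\roman*)]
\item $|A|\le2m^{\delta+z_0}$.
\item $\pi_0\le1$, $\pi_s\le1$ and $\nu_s\le n^{-\delta_s}\le\lambda_s$ for all $s\ge1$.
\item For all $\tau$ and $s\ge1$, the numbers $|A^\tau\cap S|$, $|W_s^\tau\cap S|$ and $|W_s^\tau\setminus S|$ are $1+O(\xi)$ times $K_0$, $K_s$ and $U_s$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:growth} to each pool, with that schedule's own margin. Together with \eqref{eq:beta}, it gives (i) and
\[
K_0\ge m^{\kappa(\delta+z_0)-C\epsilon},\qquad K_s\ge m^{\kappa(r_st+z_s)-C\epsilon},\qquad K_s\le U_s\le2m^{r_st+z_s}.
\]
The inequalities in \eqref{eq:z} are strict. So for small $\epsilon$, \eqref{eq:admissible} and \eqref{eq:g} give
\[
K_0\,p\ge m^{\kappa z_0-C\epsilon}\ge N,\qquad K_s(g^*)^{r_s}\ge m^{\kappa z_s-C\epsilon}\ge\mu_s,\qquad \nu_s\le2m^{z_s}\le n^{-\delta_s}.
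\]
This proves (ii). Since $\delta\ge\rho$, $t\ge\rho$ and $|z_s|\le\rho/20$, each of $K_0$, $K_s$ and $U_s$ is at least $m^{0.9\kappa\rho}$. This exceeds $\xi^{-2}$ by a power of $m$. The counts in (iii) are binomial with these means, so (iii) follows from Chernoff bounds and a union bound.
\end{proof}

\begin{lemma}\label{lem:simulate}
Condition on $\mathcal F$, suppose the statements of Lemma~\ref{lem:pools} hold, and fix $v\in V_0$. The instances $Y^{v,1},\dots,Y^{v,L}$ are independent. Each is within TV distance $O(n^{-\eta})$ of the alternative of the layered problem if $v\in S$, and of its null if $v\notin S$.
\end{lemma}

\begin{proof}
Repetition $\tau$ uses the edges from $v$ to $A^\tau$, the labels in its own blocks, edges with an endpoint in those blocks, and its own coins. All of these are fresh given $\mathcal F$, and no two repetitions share any of them. This proves independence. Now fix $\tau$.

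\emph{The nodes.} By Lemma~\ref{lem:pools},
\[
\mathbb E|R|\le|A|\,q+|A^\tau\cap S|\,p\,\pi_0\le2m^{z_0}+2N=O(n^{1-\eta}).
\]
So $|R|>n$ with probability $O(n^{-\eta})$.

If $v\in S$, then $|R\cap S|$ is binomial with success probability $p\pi_0\le p\le\xi$ and mean $(1+O(\xi))N$. By (F1), (F2) and \eqref{eq:small}, its TV distance from $\Bin(n,N/n)$ is $O(\xi+N\xi+N/n)=O(n^{-\eta})$. Give the dummy nodes label $0$. The random naming makes the set of members uniform given its size. Hence the $n$ labels are within $O(n^{-\eta})$ of iid Bernoulli$(N/n)$ labels.

If $v\notin S$, then $\mathbb E|R\cap S|\le2K_0q\pi_0=2Nq/p\le2n\xi=O(1/n)$. So all $n$ labels are zero, except with probability $O(1/n)$.

\emph{The counts.} Condition on $R$, with $|R|\le n\le1/\xi$, and on the naming. By Lemma~\ref{lem:growth}, the last step of the growth in (b) is regular, except with probability $\exp(-m^{\kappa\rho/4})$. Condition on such an outcome. The edges between the sets $B_i$ and the parts $W_s^\tau$ are still fresh, so different nodes $w$ contribute independently in (c), within and across layers.

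The final level of the short schedule is $\delta-t\le\delta-\rho$, so Lemma~\ref{lem:hit} applies. With Lemma~\ref{lem:pools}(iii), it shows that for $e\subset R$ the mean of $Y_s(e)$ after (c) is
\begin{equation}\label{eq:mean}
\pi_sU_s\,g^{r_s}(1+O(\xi))+\pi_sK_s(g^*)^{r_s}\Bigl(\prod_{i\in e}\sigma_i+O(\xi)\Bigr)
=\nu_s+\mu_s\prod_{i\in e}\sigma_i+O\bigl(\xi(\nu_s+\mu_s)\bigr).
\end{equation}
We have $n^{r_s}(\nu_s+\mu_s)\le2n^{\Gamma}$. So the means in \eqref{eq:mean} sum to $O(n^\Gamma)$, and their error terms sum to $O(\xi n^\Gamma)$. Each $w$ contributes at most one unit, and it does so with probability $O(ng^*)=O(\xi)$. By (F3), the counts after (c) are within $O(\xi n^\Gamma)$ of independent Poisson variables with the means \eqref{eq:mean}. By (F1), removing the error terms costs another $O(\xi n^\Gamma)$.

After (d), the counts are therefore within $O(\xi n^\Gamma)=O(1/n)$ of the law \eqref{eq:layered} for the given labels. Combining this with the first part proves the lemma.
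\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $P_0$ and $P_1$ be the probabilities that $\phi=1$ under the null and the alternative, so that $P_1-P_0\ge n^{-\gamma}$. Take the correct guess and condition as in Lemma~\ref{lem:simulate}. For each $v\in V_0$, the variables $\phi(Y^{v,\tau})$ are independent, with means $P_{\sigma_v}+O(n^{-\eta})$. We have $n^{-\eta}=o(n^{-\gamma})$ and $Ln^{-2\gamma}=\Omega(m^{\epsilon/2})$. By Hoeffding's inequality, applied to these variables and to $\hat P$, each $v$ is misclassified with probability at most $\exp(-\Omega(m^{\epsilon/2}))$. So $T_0=S\cap V_0$ with probability $1-o(1)$.

With probability $1-o(1)$, the set $S\cap V_0$ has $(1/2+o(1))k$ nodes. Chernoff bounds then show that every member has at least $kp/4$ neighbors in it and every non-member has fewer, since $kp$ is a positive power of $m$ and $q=o(p)$. So the candidate for the correct guess is $S$. By Lemma~\ref{lem:certify}, $S$ is certified and every certified candidate, from any guess, is a subset of $S$. The algorithm therefore outputs $S$.
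\end{proof}

\section{Proof of Theorem~\ref{thm:matched} (Lower bound under degree matching)}

We map a $\kappa$-admissible layered problem to the degree-matched model. Note that
\begin{equation}\label{eq:unary}
\kappa_0-\omega_0<\kappa(1-\delta_0)<1-\delta_0 .
\end{equation}
By \eqref{eq:b}, $c-b=O(N(a-c)/n)$, which is $o(c)$ by \eqref{eq:target} and \eqref{eq:unary}. Put $\vartheta=\bar b/\bar c$. The map $x\mapsto\bar x$ has derivative in $[1,10]$ on $[0,0.9]$. Hence
\[
0\le\bar c\,(1-\vartheta)=O(N(a-c)/n),\qquad\vartheta=1-o(1).
\]

Use two layers, of orders $r_1=2$ and $r_2=1$, with
\[
\lambda_1=4\bar c,\qquad\mu_1=\frac{4\bar a}{\vartheta^2}-4\bar c,\qquad\qquad\lambda_2=20n\bar c,\qquad\mu_2=\frac{2\lambda_2(1-\vartheta)}{\vartheta}.
\]
Then $\lambda_1\ge n^{-\delta_0}$ and $0\le\mu_1=O(a-c)=O(n^{-\omega_0})$. Also $\lambda_2\ge n^{1-\delta_0}$ and $0\le\mu_2=O(N(a-c))=O(n^{\kappa_0-\omega_0})$. So the problem is $\kappa$-admissible, with
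\[
\delta_1=\delta_0,\quad\omega_1\in(\kappa\delta_0,\,\omega_0),\qquad\qquad\delta_2=\delta_0-1,\quad\omega_2\in(\kappa\delta_2,\ \omega_0-\kappa_0).
\]
The last interval is nonempty by \eqref{eq:unary}.

For each node $i$, take $Y_2(\{i\})$ tails and an independent $\Poi(\lambda_2)$ number of heads, and shuffle them. Given the labels, this is the initial segment of an infinite sequence of iid coins, and its length is an independent Poisson variable with mean at least $40n\bar c$. The probability of heads is
\[
\frac{\lambda_2}{2\lambda_2+\mu_2u_i}=\begin{cases}1/2&\text{if }u_i=0,\\ \vartheta/2&\text{if }u_i=1.\end{cases}
\]
View $Y_1$ as a multigraph. For each of its edges, use one new coin at each endpoint, and keep the edge if both are heads. Join two nodes in the output if at least one edge between them is kept. If some node runs out of coins, output the empty graph.

Except with probability $\exp(-n^{\Omega(1)})$, we have $|\cC|\le2n^{\kappa_0}$. In that case every degree in $Y_1$ is Poisson with mean at most $4n\bar c+2n^{\kappa_0}\mu_1\le5n\bar c$, by \eqref{eq:unary}. Since $n\bar c\ge n^{1-\delta_0}$, the probability that some node runs out of coins is $\exp(-n^{\Omega(1)})$. With infinite coin sequences, the numbers of kept edges are independent Poisson variables given the labels. For a pair with no, one or two members, their means are
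\[
4\bar c\cdot\frac14=\bar c,\qquad4\bar c\cdot\frac\vartheta4=\bar b,\qquad\frac{4\bar a}{\vartheta^2}\cdot\frac{\vartheta^2}4=\bar a .
\]
So, up to TV error $\exp(-n^{\Omega(1)})$, the alternative is mapped to the alternative of $\sM(n,N,a,c)$ and the null is mapped to $G(n,c)$.

It remains to compare $G(n,c)$ with $G(n,\alpha)$. By \eqref{eq:b}, $c-\alpha=(N/n)(c-b)=O(N^2(a-c)/n^2)$. The Kullback--Leibler divergence of $G(n,\alpha)$ from $G(n,c)$ is therefore at most
\[
\frac{n^2(c-\alpha)^2}{c(1-c)}=O\bigl(n^{4\kappa_0-2-2\omega_0+\delta_0}\bigr).
\]
The exponent is strictly less than $(2\kappa-1)(2-\delta_0)\le0$. By Pinsker's inequality, both TV errors are $O(n^{-\eta'})$ for some $\eta'>0$.

By Theorem~\ref{thm:reduction}, the layered problem is hard, with some exponent $\gamma$. A test for $\sM$ with error sum at most $1-n^{-\gamma'}$, where $\gamma'<\min\{\gamma,\eta'\}$, would give a test for the layered problem with error sum at most $1-n^{-\gamma}$. This is a contradiction. \qed

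\section{Proof of Theorem~\ref{thm:hyper} (Lower bound for hypergraphs)}

\paragraph{Case (i).} Use one layer of order $r$, with $\lambda_1=\bar c\ge n^{-\delta_0}$ and $\mu_1=\bar a-\bar c\le10n^{-\omega_0}$. This problem is $\kappa$-admissible. Declare $e$ a hyperedge when $Y_1(e)\ge1$. This maps the null and the alternative exactly to those of $\sP_r(n,N,a,c)$, and Theorem~\ref{thm:reduction} applies.

\paragraph{Case (ii).} We enlarge the community by giving each node many children, as in \cite{HWX}. Choose $\theta\in(0,\,2-2\kappa_0)$, then $\kappa_1\in(0,1/2)$ and $\gamma>0$, such that
\begin{equation}\label{eq:theta}
\theta(1-\kappa_1)<1-\kappa_0,\qquad\omega_0-r(1-\theta)-3\gamma>\tfrac12\bigl(\delta_0-r(1-\theta)\bigr).
\end{equation}
By the assumption on $\omega_0$, this is possible with $\theta$ close to $2-2\kappa_0$. Given $n_1$, put
\[
n=\lceil n_1^{1/\theta}\rceil,\qquad Z=\lceil2rn/n_1\rceil^r,\qquad L=\lceil n^{3\gamma}\rceil .
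\]
Consider the layered problem on $n_1$ nodes with expected community size $n_1^{\kappa_1}$ and one layer of each order $s=1,\dots,r$, where
\[
\lambda_s=LZ\bar c,\qquad\mu_s=LZ(\bar a-\bar c).
\]
We have $\lambda_s\ge n^{r(1-\theta)-\delta_0}$ and $\mu_s=O(n^{r(1-\theta)+3\gamma-\omega_0})$. By \eqref{eq:theta}, the problem is $1/2$-admissible. It is then $\kappa$-admissible for all $\kappa$ close to $1/2$, and so it is hard.

Suppose a polynomial-time test $\phi$ for $\sP_r(n,N,a,c)$ has error sum at most $1-n^{-\gamma}$ for all large $n$. We build a consistent test for the layered problem, which gives a contradiction.

Distribute the units of each count $Y_s(e)$ independently and uniformly among cells indexed by $[L]\times[Z]$. Given the labels, the cell counts are independent and Poisson, with mean $\bar a$ if all nodes of $e$ are members and $\bar c$ otherwise. For each integer $K\le n_1$ with $K/n_1\ge N/n$, and each $\tau\in[L]$, build a hypergraph on $n$ new nodes as follows.

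Each new node picks a uniformly random parent in $[n_1]$, and is \emph{active} with probability $(N/n)/(K/n_1)$, all independently. Except with probability $\exp(-n^{\Omega(1)})$, no parent has more than $2n/n_1$ children; otherwise output the empty hypergraph. For each set $e$ of at most $r$ parents, there are then at most $Z$ sets of $r$ active nodes whose set of parents is exactly $e$. Assign to them distinct cells $(\tau,z)$ of $Y_{|e|}(e)$, and make each a hyperedge if its cell is nonempty. Every $r$-set containing an inactive node is a hyperedge independently with probability $c$.

Under the null, for every $K$, the $L$ hypergraphs are independent samples from the null of $\sP_r$, up to the exponentially small error above. Under the alternative, \eqref{eq:theta} shows that $K=|\cC|$ is among the values tried, with probability $1-o(1)$. For this $K$, the active children of members form a community with iid Bernoulli$(N/n)$ labels. Given $\cC$, the $L$ hypergraphs are then independent samples from the alternative of $\sP_r$, up to the same error.

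Reject if, for some $K$, the frequency of $\phi=1$ on these $L$ hypergraphs exceeds its frequency on $L$ simulated null samples by at least $n^{-\gamma}/2$. Since $Ln^{-2\gamma}\ge n^\gamma$, Hoeffding's inequality and a union bound over $K$ show that both errors tend to $0$. \qed

\section{Proof of Corollary~\ref{cor:approx} (Optimal approximation exponents)}

We first bound the density of small sets under the null of $\sP_r$. Suppose $\ell_0^{\,r-1}c\le n^{-\zeta}$ for a constant $\zeta>0$, and put $D=\lceil3+2/\zeta\rceil$. For $\ell\le\ell_0$, the probability that some $\ell$ nodes span at least $D\ell$ hyperedges is at most
\[
n^\ell\Bigl(\frac{e\,\ell^{r}c}{D\ell}\Bigr)^{D\ell}\le n^{\ell-\zeta D\ell}\le n^{-\ell}.
\]
So with probability $1-o(1)$, every set of $\ell\le\ell_0$ nodes spans fewer than $D\ell$ hyperedges, for all $\ell\ge1$.

For Densest $k$-Subgraph, fix a small $\eta'>0$ and take
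\[
r=2,\qquad N=n^{1/2-\eta'},\qquad c=n^{-1/2},\qquad a=c+n^{-1/4-\eta'},\qquad k=\lceil2N\rceil .
\]
This testing problem is hard by Theorem~\ref{thm:hyper}(i). Under the null, the optimum is $O(k)$ by the bound above. Under the alternative, Chernoff bounds show that $\cC$ has at most $k$ nodes and spans $\Omega(N^2a)=\Omega(kn^{1/4-2\eta'})$ edges. If $2\eta'<\eta$, an approximation within $n^{1/4-\eta}$ would distinguish the two cases.

For Minimum $k$-Union, fix $r\ge4$, let the sets be the hyperedges, and take
\[
N=n^{1/2-1/r^2},\qquad c=n^{2-r},\qquad a=c+n^{-(r-2)/2-1/r^2},\qquad k=\lfloor n^{1-2/r}\rfloor .
\]
This problem is also hard by Theorem~\ref{thm:hyper}(i). With probability $1-o(1)$, we have $k\le M\le n^2$ under both hypotheses. Under the alternative, $\cC$ spans $\Omega(N^ra)=\Omega(n^{1-(r+1)/r^2})$ hyperedges, which is more than $k$. So the optimum is at most $|\cC|\le2\sqrt n$. Under the null, $k^{r-1}c\le n^{-1+2/r}\le n^{-1/2}$, so the bound above shows that any $k$ hyperedges cover $\Omega(k)$ nodes. The ratio of the two optima is $\Omega(n^{1/2-2/r})=\Omega(M^{1/4-1/r})$. Taking $r>1/\eta$ proves the claim. \qed

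\section{Proof of Theorem~\ref{thm:equiv} (Equivalence of the conjectures)}

Assume (a), and consider parameters $(\kappa_0,\omega_0,\delta_0)$ as in (b), (c) or (d). If $\kappa_0<1/2$, choose $\kappa$ with $\kappa_0<\kappa<\min\{1/2,\ \omega_0/\delta_0\}$, and apply Theorem~\ref{thm:matched} or Theorem~\ref{thm:hyper}(i). If $\kappa_0\ge1/2$, apply Theorem~\ref{thm:hyper}(ii), noting that (a) implies that $\rH$ holds near $1/2$. So all these problems are hard, and (b)--(d) hold.

Statement (d) contains (c), because $\kappa\delta\ge\delta/2+2(\kappa-1/2)$ when $\kappa<1/2$ and $\delta<1$.

Finally, assume (b) or (c). Fix $\kappa\in(0,1/2)$, any irrational $\delta\in(0,1)$ and any $\omega\in(\kappa\delta,\min\{\kappa,\delta\})$. Suppose a polynomial-time algorithm recovers $\cC$ exactly, with probability tending to $1$, in the corresponding model. Run it, and reject the null if its output is a nonempty certified set. In both models the null has edge probability at most $c$, so this test is consistent by Lemma~\ref{lem:certify}. That contradicts the assumption. Hence $\rH(\kappa)$ holds, which proves (a). \qed

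\begin{thebibliography}{99}

\bibitem{AAK} N.~Alon, A.~Andoni, T.~Kaufman, K.~Matulef, R.~Rubinfeld and N.~Xie. Testing $k$-wise and almost $k$-wise independence. In \emph{STOC}, 2007.

\bibitem{ACV} E.~Arias-Castro and N.~Verzelen. Community detection in dense random networks. \emph{Annals of Statistics}, 42(3):940--969, 2014.

\bibitem{BH} A.~D. Barbour and P.~Hall. On the rate of Poisson convergence. \emph{Mathematical Proceedings of the Cambridge Philosophical Society}, 95(3):473--480, 1984.

\bibitem{BCCFV} A.~Bhaskara, M.~Charikar, E.~Chlamt\'a\v{c}, U.~Feige and A.~Vijayaraghavan. Detecting high log-densities: an $O(n^{1/4})$ approximation for densest $k$-subgraph. In \emph{STOC}, 2010.

\bibitem{BB20} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. In \emph{COLT}, 2020.

\bibitem{BBH} M.~Brennan, G.~Bresler and W.~Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. In \emph{COLT}, 2018.

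\bibitem{BJ} G.~Bresler and T.~Jiang. Detection-recovery and detection-refutation gaps via reductions from planted clique. In \emph{COLT}, 2023.

\bibitem{CDK} E.~Chlamt\'a\v{c}, M.~Dinitz and R.~Krauthgamer. Everywhere-sparse spanners via dense subgraphs. In \emph{FOCS}, 2012.

\bibitem{CDM} E.~Chlamt\'a\v{c}, M.~Dinitz and Y.~Makarychev. Minimizing the union: tight approximations for small set bipartite vertex expansion. In \emph{SODA}, 2017.

\bibitem{CM} E.~Chlamt\'a\v{c} and P.~Manurangsi. Sherali--Adams integrality gaps matching the log-density threshold. arXiv:1804.07842, 2018.

\bibitem{DMW} A.~Dhawan, C.~Mao and A.~S. Wein. Detection of dense subhypergraphs by low-degree polynomials. arXiv:2304.08135, 2023.

\bibitem{HWX} B.~Hajek, Y.~Wu and J.~Xu. Computational lower bounds for community detection on random graphs. In \emph{COLT}, 2015.

\bibitem{HS} S.~Hirahara and N.~Shimizu. Planted clique conjectures are equivalent. In \emph{STOC}, 2024.

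\bibitem{JKTZ} J.~Jin, Z.~T. Ke, P.~Turner and A.~R. Zhang. Phase transition for detecting a small community in a large network. In \emph{ICLR}, 2023.

\bibitem{JPRX} C.~Jones, A.~Potechin, G.~Rajendran and J.~Xu. Sum-of-squares lower bounds for densest $k$-subgraph. In \emph{STOC}, 2023.

\bibitem{LeCam} L.~Le~Cam. An approximation theorem for the Poisson binomial distribution. \emph{Pacific Journal of Mathematics}, 10(4):1181--1197, 1960.

\bibitem{LZ} Y.~Luo and A.~R. Zhang. Open problem: average-case hardness of hypergraphic planted clique detection. In \emph{COLT}, 2020.

\bibitem{Mao} S.~Mao. The polynomial-time low-degree conjecture is false. arXiv:2607.20318, 2026.

\bibitem{SS} S.~Shelah and J.~Spencer. Zero-one laws for sparse random graphs. \emph{Journal of the American Mathematical Society}, 1(1):97--115, 1988.

\end{thebibliography}

\end{document}
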